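\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{cor}{Corollary}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Kt}{\widetilde K}
\begin{document}

\title{Rhombus Tilings of a Hexagon with Holes in General Position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic number of rhombus tilings of a large hexagon with finitely many triangular holes, of any fixed sizes and of total charge zero, placed at arbitrary distinct points inside the arctic ellipse. The holes interact like electric charges in the hyperbolic plane whose Klein model is this ellipse, and all constants are explicit. The result extends to holes of any shape and to a class of polygons with arbitrarily many sides.
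\end{abstract}

\maketitle

\section{Introduction}

Plane partitions in a box are the same objects as rhombus tilings of a hexagon, and MacMahon's product \cite{MM} counts them. Propp \cite{Pr} asked what becomes of this count when a few unit triangles are taken out. There are exact answers for special positions, such as a rhombus on a symmetry axis \cite{FK} or two triangles meeting in a point of that axis \cite{Ei}. A single triangular hole anywhere already leads to a determinant of unbounded size \cite{Ro}. For holes in general position one therefore asks for asymptotics.

This question goes back to Fisher and Stephenson \cite{FS}. The \emph{charge} $q$ of a hole is the excess of its unit triangles of one orientation over those of the other. Ciucu \cite{C3} conjectured that distant holes in a homogeneous sea of rhombi have correlation proportional to $\prod \operatorname{dist}_{ij}^{\,q_iq_j/2}$, as in planar electrostatics. This has been proved for several families \cite{C1,C2,CF}, and image charges have been found at some straight boundaries \cite{CK}. Dub\'edat \cite{Du} proved the analogue for unit holes in the square lattice and related graphs.

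A hexagon, however, is not homogeneous. Its tilings are frozen outside the inscribed ellipse, and inside it their statistics vary from point to point \cite{CLP}. We treat holes spread over this ellipse. The hard case is that of odd charges, where the count is not a fixed-size minor of the inverse Kasteleyn matrix.

We draw the triangular lattice on $\mathbb Z^2$, with edge directions $(1,0)$, $(0,1)$, $(1,1)$. For $v=(x,n)$, the edge from $v$ to $v+(1,0)$ has a black unit triangle $B(v)$ below it and a white one $W(v)$ above it. Let $T_q(v)$ be the lattice triangle with a side from $v$ to $v+(q,0)$, lying below this side if $q>0$ and above it if $q<0$. Its charge, black minus white, is $q$, and $T_0(v)$ is empty. We write $M(R)$ for the number of tilings of $R$, and $(z)_k=z(z+1)\cdots(z+k-1)$.

The hexagon with sides $a,b,c$ is
$$H=\{0\le n\le N,\ \ 0\le x\le a+c,\ \ -b\le x-n\le c\},\qquad N=a+b.$$
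Inside the inscribed ellipse, the equation
\begin{equation}\label{quad}
nz^2+\big((a+b)x+(a+c)n-bc\big)z+a(a+b+c)x=0
\end{equation}
has a root $z=z(v)$ in the upper half-plane. With $h=N-n$ and $P(z)=(z)_a(z+a+c)_b$, put
\begin{equation}\label{data}
\begin{gathered}
\zeta=\frac{z+x}{z+x+h},\qquad \theta=\arg\zeta,\qquad \ell=\frac{|\partial z/\partial x|}{\Im z},\\
U=\frac12\log\left|\frac{h!\,(h-1)!\,P(z)^2}{(z+x)_{h+1}(z+x+1)_{h-1}}\right|.
\end{gathered}
\end{equation}
An index $j$ means evaluation at the point $v_j$. Let $\delta_{ij}$ be the hyperbolic distance between $z_i$ and $z_j$, so that
\begin{equation}\label{sinh}
\sinh\delta_{ij}=\frac{|z_i-z_j|\,|z_i-\bar z_j|}{2\Im z_i\,\Im z_j}.
\end{equation}
The coefficients of \eqref{quad} are affine in $v$. Hence $\delta_{ij}$ is the distance between $v_i$ and $v_j$ in the Klein model on the ellipse, and $\ell$ is the hyperbolic length element in the horizontal direction. Finally, with Barnes' function $G$, let
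$$\gamma_k=G(1+k/2)^2\,(2\pi)^{-k/2}.$$

\begin{theorem}\label{th1}
Let $a,b,c$ be fixed positive multiples of $N$, up to $O(1)$. Fix integers $q_1,\dots,q_p$ with sum zero, and let the points $v_j/N$ converge to distinct points inside the limiting ellipse. Then, as $N\to\infty$,
\begin{multline}\label{main}
\frac{M\big(H\setminus\bigcup_jT_{q_j}(v_j)\big)}{M(H)}\sim
\prod_j\gamma_{|q_j|}\,|\zeta_j|^{q_j(q_j-1)/2}\,(2\ell_j\sin\theta_j)^{q_j^2/4}\,e^{q_jU_j}\\
\times\prod_{i<j}(\sinh\delta_{ij})^{q_iq_j/2}.
\end{multline}
\end{theorem}

The hexagon belongs to a class of polygons studied by Petrov \cite{P1,P2}. Take integers $0=s_1<t_1<\dots<s_k<t_k=c+N$, with $k\ge2$ and $\sum(t_i-s_i)=N$, which up to $O(1)$ are distinct fixed multiples of $N$. Let $R$ be the trapezoid $\{0\le n\le N,\ 0\le x\le c+n\}$ with the triangles $T_{t_i-s_i}((s_i,N))$ cut off. Its \emph{liquid region} is the set of points of $R$ at which
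\begin{equation}\label{saddle}
\prod_i\frac{z+t_i}{z+s_i}=\frac{z+x+h}{z+x}
\end{equation}
has a root $z$ in the upper half-plane. We keep \eqref{data} and \eqref{sinh}, now with $P(z)=\prod_i(z+s_i)_{t_i-s_i}$. The case $k=2$ is the hexagon.

\begin{theorem}\label{th2}
Formula \eqref{main} holds for these polygons as well, if the $v_j/N$ converge to distinct points of the limiting liquid region. More generally, let $O_1,\dots,O_p$ be any fixed finite sets of unit triangles whose charges $q_j$ have sum zero. Then
\begin{multline*}
\frac{M\big(R\setminus\bigcup_j(O_j+v_j)\big)}{M(R)}=
\Big(\prod_jc(O_j,\lim\zeta_j)+o(1)\Big)\prod_j\ell_j^{q_j^2/4}e^{q_jU_j}\\
\times\prod_{i<j}(\sinh\delta_{ij})^{q_iq_j/2},
\end{multline*}
where $c(O,\zeta)\ge0$ depends only on $O$ and $\zeta$.
\end{theorem}

For two missing unit triangles, Theorem~\ref{th1} reads as follows.

\begin{cor}
If $v_1/N$ and $v_2/N$ tend to distinct points inside the ellipse, then
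$$\frac{M\big(H\setminus(B(v_1)\cup W(v_2))\big)}{M(H)}\sim
\frac{G(3/2)^4}{2\pi}\,\frac{(4\ell_1\ell_2\sin\theta_1\sin\theta_2)^{1/4}}{\sqrt{\sinh\delta_{12}}}\;e^{U_1-U_2}.$$
\end{cor}

By \eqref{sinh}, each hole feels the other holes and also their mirror images in the arctic curve, which carry the same sign. For small $\delta_{ij}$ the interaction becomes the flat one, whereas for large $\delta_{ij}$ its logarithm is linear in the distance. For two triangles sharing a vertex, Theorem~\ref{th2} returns the asymptotic formula of \cite{Ei} (see Section~\ref{last}). Holes on or outside the arctic curve are not covered.

The proofs use only three properties of the region, listed in Section~\ref{kast}. We expect that Huang's recent construction \cite{Hu} supplies them for more general polygons, but we have not checked this.

The shape of \eqref{main} is what the Coulomb gas heuristic suggests for a free field in the complex structure of Kenyon and Okounkov \cite{KO}. Constants of the form $\gamma_k$ occur in Ciucu's flat formulas. Moving the holes and studying a Kasteleyn matrix with branch cuts is Dub\'edat's strategy \cite{Du}; see also \cite{CHI}. Weighted estimates proved by rescaling are a standard tool in gluing constructions. What lets us work in a varying background is that we use only \emph{mixed} differences in the positions of two holes, and then determine the remaining factor by exchanging their charges. In this way leading-order asymptotics suffice throughout.

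\section{Outline of the proofs of Theorems~\ref{th1} and \ref{th2}}

{\bf Outline of the proof of Theorem~\ref{th1}.}
Let $\Xi$ be the logarithm of the left side of \eqref{main} divided by the right side. We have to show that $\Xi\to0$.

\smallskip
{\it Step 1: Tilings are counted by a determinant (Section~\ref{kast}).}
Away from the holes, solutions of the associated linear equations are described by holomorphic functions of $z$.

\smallskip
{\it Step 2: One triangular hole in the plane can be treated exactly (Section~\ref{one}).}
Generating functions along one row give all the solutions that we need.

\smallskip
{\it Step 3: The two descriptions can be glued (Sections~\ref{apr} and \ref{glue}).}
An a priori estimate shows that the glued functions are close to true solutions.

\smallskip
{\it Step 4: Passing two units of charge from one hole to another changes $\Xi$ by $o(1)$ (Section~\ref{charge}).}
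This leaves only holes of charge $\pm1$.

\smallskip
{\it Step 5: The mixed differences of $\Xi$ have a small sum (Section~\ref{move}).}
This remains true when two holes come close to each other.

\smallskip
{\it Step 6: A close pair of opposite unit holes gives a Toeplitz determinant (Section~\ref{pair}).}
Together with Steps 4 and 5, this removes the holes two at a time.

\smallskip
{\bf Outline of the proof of Theorem~\ref{th2} (Section~\ref{last}).}
The steps above apply to all our polygons. Replacing triangles by other holes of the same charges multiplies the count by a determinant of fixed size, which factors in the limit.

\section{The Kasteleyn matrix}\label{kast}

We write $F(v)$ for the value of a function at $B(v)$, and $KF(v)$ for the value at $W(v)$ of
$$KF(x,n)=F(x,n)+F(x+1,n+1)-F(x,n+1).$$
Up to signs of rows and columns, $K$ is the adjacency matrix. So $M(R)=|\det K|$ by Kasteleyn's theorem (see \cite{Ke}).

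Suppose that unit triangles are deleted, equally many of each colour. Mark a corner of each, and join the marks in pairs by lattice paths, called \emph{cuts}. Multiply an entry by $-1$ each time a cut runs along the common side of its two triangles. A cycle of triangles crosses the cuts an odd number of times exactly when it surrounds an odd number of deleted triangles, which is exactly when Kasteleyn's sign rule fails. Hence the resulting matrix $\Kt$ again counts the tilings, as $|\det\Kt|$. Other cuts only change signs of rows and columns.

For a hole $T_q$ we delete just the $|q|$ unit triangles along one side, since the rest of $T_q$ is then tiled in a forced way. We use the horizontal side unless we say otherwise. One cut leaves the hole if $q$ is odd, and none is needed if $q$ is even.

For $\Im\zeta>0$ put
$$E(v)=\zeta^x(1-\zeta)^{-n},\qquad Z(v)=x+\frac{n\zeta}{1-\zeta},\qquad
A(v)=\frac1{2\pi i}\int_{\bar\zeta}^{\zeta}\frac{X^{x-1}\,dX}{(1-X)^n}.$$
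The integral follows the circle $|X|=|\zeta|$, through the positive axis if $n\le0$ and through the negative axis if $n>0$. In the whole plane $KE=0$, and $A(v-v')$ inverts $K$ on both sides. The endpoints of the integral give
\begin{equation}\label{A}
A(v)=\frac1\pi\Im\frac{E(v)}{Z(v)}+O\Big(\frac{|E(v)|}{|v|^2}\Big),\qquad
A(x,0)=|\zeta|^x\,\frac{\sin x\theta}{\pi x}.
\end{equation}

We call a sequence of simply connected tileable regions \emph{regular} if it comes with functions $z,\zeta,\F,\G$ of the following kind. As functions of $v/N$, both $z/N$ and $\zeta$ converge, with all derivatives, on compact subsets of an open set $\mathcal L$. The first limit is a diffeomorphism onto the upper half-plane, and the second has positive imaginary part. The functions $\F$, on black triangles, and $\G$, on white ones, are complex and nonzero. Uniformly for $v/N$ and $v'/N$ in compact subsets of $\mathcal L$, the following hold.
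\begin{itemize}
\item[(R1)] $z_n=z_x\zeta/(1-\zeta)$ and $\F\G=z_x(1+O(1/N))$. For each unit step $e$, $\F(v+e)=\F(v)(E(e)+O(1/N))$, where $E$ is formed with $\zeta(v)$.
\item[(R2)] $K\F=O(N^{-2}|\F|)$ and $\G K=O(N^{-2}|\G|)$.
\item[(R3)] For some $\kappa\in(0,1/4]$, whenever $|v-v'|/N$ is bounded below,
\begin{multline*}
K^{-1}(v,v')=\pm\frac1\pi\Im\bigg[\F(v)\bigg(\frac{\G(v')}{z(v)-z(v')}+\frac{\overline{\G(v')}}{z(v)-\overline{z(v')}}\bigg)\bigg]\\
+O\big(N^{-1-\kappa}|\F(v)\G(v')|\big).
\end{multline*}
\end{itemize}
Here $z_x,z_n$ are partial derivatives. The sign in (R3) is fixed and plays no role. For a regular sequence we put $\ell=|z_x|/\Im z$ and $U=\frac12\log|\F/\G|$. We prove both theorems for every regular sequence.

\begin{lemma}\label{reg}
The polygons of Theorem~\ref{th2} are regular, and $\frac12\log|\F/\G|$ differs from the function $U$ in \eqref{data} by $O(1/N)$.
\end{lemma}

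\begin{proof}
Put
$$\Phi_v(u)=\frac{h!\,P(u)}{(u+x)_{h+1}},\qquad \Psi_v(u)=\frac{(u+x+1)_{h-1}}{(h-1)!\,P(u)}.$$
For every $u$ we have $K\Phi=0$ and $\Psi K=0$. We use the following results of Petrov, whose horizontal coordinate is $-x$; see \cite[Sections 5--7]{P1} and \cite[Section 4]{P2}.

The root $z$ of \eqref{saddle} is simple, and it maps the liquid region diffeomorphically onto the upper half-plane. Apart from an explicit binomial term, $K^{-1}(v,v')$ is a double contour integral of $(2\pi i)^{-2}\Phi_v(u)\Psi_{v'}(u')/(u-u')$. For two points in the bulk of the liquid region, at distance of order $N$, it equals the sum of the four saddle point contributions from $u\in\{z(v),\overline{z(v)}\}$ and $u'\in\{z(v'),\overline{z(v')}\}$. The error is smaller than each contribution by a power of $N$.

By \eqref{saddle}, $(\log\Phi_v)'(z)=O(1/N)$, while $S=(\log\Phi_v)''(z)$ has exact order $1/N$. Let $\F(v)$ and $\G(v)$ be the integrals of $\Phi_v/\sqrt{2\pi}$ and $i\Psi_v/\sqrt{2\pi}$ over segments of steepest descent through $z(v)$, whose length is a small multiple of $N$. With suitable orientations,
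$$\F=\frac{\Phi_v(z)}{\sqrt{-S}}\,(1+O(1/N)),\qquad \G=\frac{\Psi_v(z)}{\sqrt{-S}}\,(1+O(1/N)).$$
This gives the claim about $U$, and the four saddle contributions add up to (R3). Neighbouring points can use the same segment, at an exponentially small cost, which gives (R2). Differentiating \eqref{saddle} yields $z_n/z_x=(z+x)/h$ and $z_x=-\Phi_v(z)\Psi_v(z)S^{-1}(1+O(1/N))$. Together with the ratios $\Phi_{v+e}/\Phi_v$, this is (R1).
\end{proof}

In what follows, all discs lie in $N$ times a fixed compact subset of $\mathcal L$. ``Holomorphic'' refers to the coordinate $z$.

\begin{lemma}\label{hol}
{\rm(i)} If $f$ is holomorphic and $|f|\le1$ on the disc of radius $t\ge4$ about $v$, then at $v$
$$K(\F f)=O(t^{-2}|\F|),\qquad (\G f)K=O(t^{-2}|\G|).$$
{\rm(ii)} Let $t\to\infty$. Suppose that $F$ is real, $|F|\le|\F|$ and $KF=o(|\F|/t)$ on a disc of radius $t$. Then on the concentric disc of radius $t/2$,
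$$F=\Im(\F f)+o(|\F|),$$
where $f$ is holomorphic and uniformly bounded. The function $f$ is determined up to $o(1)$.
\end{lemma}

\begin{proof}
(i) Expand $f$ by Taylor's formula. The constant term contributes $O(N^{-2})$, by (R2). The linear term cancels up to $O(1/(Nt))$, by (R1). The remainder is $O(t^{-2})$.

(ii) Fix $v$ in the smaller disc and let $s=t^{1/4}$. Define a function $Y$ on white triangles by $Y(v')=A(v-v')$ for $|v-v'|\le s$, and by
$$Y(v')=\frac1\pi\Im\frac{\F(v)\G(v')}{z(v)-z(v')}\qquad\text{for }|v-v'|\ge2s,$$
using a smooth cutoff in between. We measure sizes in units of $|\F(v)/\F(v')|$. By \eqref{A} and (R1), the two expressions differ in the annulus by $O(s^{-2}+s/N)=O(s^{-2})$. With (i), it follows that $YK$ is the unit mass at $v$ plus an error. This error vanishes for $|v-v'|<s/2$ and is $O(|v-v'|^{-3})$ elsewhere, so its sum is $O(1/s)$.

Let $\chi$ be a smooth cutoff, supported in the large disc and equal to $1$ up to radius $3t/4$. Then
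$$F(v)=\sum_{v'}Y(v')\,K(\chi F)(v')+o(|\F(v)|).$$
Write $K(\chi F)=\chi KF+[K,\chi]F$. The first term contributes $o(|\F(v)|)$. The second is $O(|\F|/t)$ and is supported at distance of order $t$ from $v$. So we may take
$$f(z)=\frac1\pi\sum_{v'}\frac{\G(v')\,([K,\chi]F)(v')}{z-z(v')}.$$
The last assertion holds because $\F(v+(1,0))/\F(v)$ stays away from the real axis.
\end{proof}

\section{One hole in the plane}\label{one}

Fix $\zeta$, and let $\theta=\arg\zeta$. All estimates are locally uniform in $\zeta$. Let $K_q$ be the matrix of the plane with the hole $T_q(0)$. Thus we delete $B(x,0)$ for $0\le x<q$, or $W(x,0)$ for $q\le x<0$. The entry joining $B(x,0)$ and $W(x,0)$ is $1$ for $x\le\min(0,q)$ and $(-1)^q$ otherwise; this also applies to triangles that are put back. Powers of $Z$ are taken with $-2\pi<\arg Z\le0$.

We define two linear forms, where $KF$ includes the signs just described:
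$$(\lambda F,\lambda'F)=\begin{cases}
\big(F(q,0),\ F(-1,0)\big)&q\ge0,\\
\big(KF(-1,0),\ F(-1,0)\big)&q=-1,\\
\big(KF(q,0),\ KF(-1,0)\big)&q\le-2.
\end{cases}$$
Imposing $\lambda F=\lambda'F=0$ deletes black triangles or restores white ones. It turns $T_q(0)$ into $T_{q+2}((-1,0))$. We call this \emph{raising} the hole.

\begin{lemma}\label{local}
{\rm(i)} If $K_qF=0$ and $F=O(|E||v|^{q/2-\varepsilon})$ for some $\varepsilon>0$, then $F=0$.

{\rm(ii)} For $\xi\in\mathbb C$ there is a real solution $F^\xi$ of $K_qF^\xi=0$, real-linear in $\xi$, with
$$F^\xi=\Im(\xi EZ^{q/2})+O(|\xi||E||v|^{q/2-1}).$$

{\rm(iii)} The determinant of the real-linear map $\xi\mapsto(\lambda F^\xi,\lambda'F^\xi)$ has absolute value
$$J=\pi\,\frac{\gamma_{|q+2|}}{\gamma_{|q|}}\,(2\sin\theta)^{q+1}|\zeta|^{q-1}.$$

{\rm(iv)} For $q\ne0$ there is a real function
$$\psi=\Im(\eta EZ^{q/2-1})+O(|E||v|^{q/2-2}),$$
with $\eta\ne0$ smooth in $\zeta$, which has the following properties. If $q>0$, it solves the equations with $B(0)$ put back, and $\psi(0)=1$. If $q<0$, then $K_q\psi$ is the unit mass at $W(0)$. In both cases $|\lambda\psi|=|\zeta|^q$, and
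$$\eta\,\frac{\lambda F^\xi}{\lambda\psi}=\frac q2\Big(\xi+\frac{\eta}{\bar\eta}\,\bar\xi\Big).$$
\end{lemma}

\begin{proof}
Let $K_qF=0$ and $F=O(|E||v|^{q/2})$. Set $F=0$ on deleted triangles, and put
$$g_x=|\zeta|^{-x}F(x,0),\qquad g_x^+=|\zeta|^{-x}\big(F(x,1)-F(x+1,1)\big).$$
Then $g^+=g$ to the left of the hole and $g^+=(-1)^qg$ to its right. Inside the hole both sequences vanish if $q>0$, and they are unrelated if $q<0$.

Regard $\hat g=\sum g_xt^x$ and $\hat g^+=\sum g_x^+t^x$ as distributions on $|t|=1$. Let $I_+$ be the open arc $|\arg t|<\theta$, and $I_-$ the complementary open arc. Passing from a row to the row below multiplies the transform by $1-|\zeta|/t$. This factor has modulus less than $|1-\zeta|$ on $I_+$ and greater on $I_-$. The growth bound, as $n\to-\infty$ and as $n\to+\infty$, therefore forces
$$\hat g=0\text{ on }I_-,\qquad \hat g^+=0\text{ on }I_+.$$
The transforms of the rows $n\ge1$ vanish on $I_+$ for the same reason. Hence $g$ and $g^+$ determine $F$.

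Let $Q(t)=1-2t\cos\theta+t^2$, and define
$$S_+=\sum_{x\ge q}g_xt^x\quad(q\ge0),\qquad S_+=\sum_{x\ge q}(g_x-g_x^+)t^x\quad(q<0).$$
We claim that
\begin{equation}\label{gf}
S_+=t^qQ(t)^{-q/2}\varpi(t),
\end{equation}
where $\varpi$ is rational, has poles only at $e^{\pm i\theta}$, and vanishes at infinity.

For $q\ge0$ put $S_-=\sum_{x<0}g_xt^x$. For odd $q<0$ put $S_-=\sum_{x<0}(g_x+g_x^+)t^x$. In both cases $S_++S_-=0$ on $I_-$, and $(-1)^qS_++S_-=0$ on $I_+$. The continuations of $Q^{q/2}$ across the two arcs also differ by $(-1)^q$. So $t^{-q}Q^{q/2}S_+$ extends to a single-valued function on the sphere minus $e^{\pm i\theta}$, which is $O(1/t)$ at infinity. Its singularities are poles, because the coefficients grow polynomially.

For even $q<0$, the series $S_+=\hat g-\hat g^+$ is a Laurent polynomial with exponents in $[q,-1]$, and \eqref{gf} is immediate. In this case $\hat g$ is $S_+$ restricted to $I_+$. Terms supported at the endpoints cannot occur, since $g$ decays.

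In all cases, a pole of $\varpi$ of order $k\ge1$ produces a nonzero term $x^{q/2+k-1}e^{\pm ix\theta}$ in $g_x$ as $x\to+\infty$. Under the hypothesis of (i) there is thus no pole. So $\varpi=0$ and $F=0$.

The construction can be reversed. Take
$$\varpi=\frac{\sigma}{1-te^{i\theta}}+\frac{\bar\sigma}{1-te^{-i\theta}},\qquad\sigma\in\mathbb C.$$
Recover $g$ and $g^+$ from \eqref{gf}. Define $F(x,n)$ by pairing $X^x(1-X)^{-n}$, where $X=|\zeta|/t$, with $\hat g$ for $n\le0$ and with $\hat g^+$ for $n\ge1$.

These distributions are analytic inside their arcs. At the ends they have singularities of order $-q/2-1$: powers, finite parts, or derivatives of point masses. The interior of an arc contributes less than $|E|$ times any power of $1/|v|$. This follows by integration by parts if $|n|\le\log^2|v|$, and from the size of the integrand otherwise. At $X=\zeta$ the logarithmic derivative of $X^x(1-X)^{-n}$ is $Z/\zeta$. The endpoint expansion therefore gives (ii) in each closed half-plane. The two amplitudes agree, because $g=g^+$ on the far left.

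Reading off the amplitude from $g_x$ as $x\to+\infty$, we find
$$|\xi|=|\sigma|\,(2\sin\theta)^{-q/2}\cdot\begin{cases}2/\Gamma(1+q/2)&q\ge0,\\ \Gamma(-q/2)/\pi&q<0.\end{cases}$$
The behaviour of \eqref{gf} at $0$ and at $\infty$ gives
$$\lambda F=2|\zeta|^q\Re\sigma,\qquad \lambda'F=\pm2|\zeta|^{-1}\Re(\sigma e^{-i\theta}).$$
For $q=-1$ the second expression is $2\lambda'F-\lambda F$ instead. So the determinant with respect to $\sigma$ has absolute value $4|\zeta|^{q-1}\sin\theta$, or half of this if $q=-1$. Since $\gamma_{k+2}/\gamma_k=\Gamma(1+k/2)^2/(2\pi)$, part (iii) follows.

For (iv), take $\varpi=1$. Then $S_-$, or $S_+$ if $q$ is even and negative, acquires a constant term $\pm1$. This yields $\psi$ up to sign, and the sign does not affect the claims. Here $\lambda\psi=|\zeta|^q$, so $\lambda F^\xi/\lambda\psi=\sigma+\bar\sigma$. Multiplication of a generating function by $1-te^{i\theta}$ changes $x^{q/2}e^{ix\theta}$ into $\frac q2x^{q/2-1}e^{ix\theta}$, to leading order. Hence $\sigma\eta=\frac q2\xi$, and the last formula follows.
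\end{proof}

A rotation by $120^\circ$ preserves the colours, and it preserves $K$ up to signs of rows and columns. Up to such signs it takes $E$ to a function of the same kind, and it takes $Z$ to a multiple of the corresponding linear form. So Lemma~\ref{local} also holds when a hole is represented by one of its other sides. Then $Z$ is normalized to be $1$ on a unit step along that side.

\section{An a priori estimate}\label{apr}

Consider holes $T_{q_l}(v_l)$ with fixed charges of sum zero, and with $v_l/N$ in a compact subset of $\mathcal L$. Charge zero is allowed. We call the holes \emph{separated} if their mutual distances are at least a fixed multiple of $N$. We also allow one exceptional pair, at any distance $d$. For separated holes we put $d=N$. We choose the cuts so that, up to a distance of order $d$ from each hole, $\Kt$ agrees with the matrix of Section~\ref{one}.

Put
$$\rho_l(v)=1+|v-v_l|,\qquad\rho=\min_l\rho_l,\qquad \mu=\prod_l\rho_l^{q_l/2},$$
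$$m(z)=\prod_l\big((z-z_l)(z-\bar z_l)\big)^{q_l/2}.$$
The branch of $m$ is positive on the real axis and changes sign across the cuts. Away from the holes, $|m|\asymp\mu$. Near $v_l$, the product $\F m$ is to leading order $C_l\,E(v-v_l)Z(v-v_l)^{q_l/2}$, where
\begin{equation}\label{C}
C_l=\F(v_l)\,\big(2i\,z_x(v_l)\Im z_l\big)^{q_l/2}\prod_{k\ne l}\big((z_l-z_k)(z_l-\bar z_k)\big)^{q_k/2}.
\end{equation}
Thus $|C_l|\asymp|\F(v_l)|\,\mu(v_l)$. Fix an index $j$, let $\varepsilon=\kappa/4$, and define the weight
$$\Omega=|\F|\,\mu\,\rho_j^{-1+2\varepsilon}\rho^{-\varepsilon}.$$
Let $\D$ be a hyperbolic disc, fixed on the scale $N$, which contains the holes and cuts well inside it.

\begin{lemma}\label{est}
If $N$ and $d$ are large enough, then $\Kt$ is invertible. Whenever $\Kt F$ is supported in $\D$,
$$\max_{\D}\frac{|F|}{\Omega}\le\mathrm{const}\cdot\max_{\D}\frac{\rho\,|\Kt F|}{\Omega}.$$
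\end{lemma}

\begin{proof}
Take strictly larger concentric discs $\D'\subset\D''$. If the estimate fails, there is a sequence with $N,d\to\infty$ and real $F$ such that $\Kt F=o(\Omega/\rho)$ and $\max_{\D''}|F|/\Omega=1$.

Let $\chi$ be a smooth cutoff on the scale $N$, equal to $1$ near $\D$ and supported well inside $\D'$. The function $(1-\chi)F$ does not see the holes or the cuts. Hence
\begin{equation}\label{outer}
(1-\chi)F=-K^{-1}[K,\chi]F.
\end{equation}
We insert (R3) and draw two conclusions. First, $|F|/\Omega$ on $\D''\setminus\D'$ is bounded by a constant times its maximum on $\D'$. So there is $v_*\in\D'$ at which $|F|/\Omega$ is bounded below. Second, on $\D''\setminus\D'$ we have $F=\Im(\F f_0)+o(\Omega)$. Here $f_0$ is holomorphic and $O(N^{\varepsilon-1})$ on the sphere outside $z(\D')$ and its mirror image, real on the real axis, and zero at infinity.

Let $t=\rho(v_*)$. After passing to a subsequence, there are three cases.

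{\it Case 1: $t$ is bounded.} Centre at the nearest hole and divide $F$ by $\Omega(v_*)$. As $d\to\infty$, a subsequence converges to a nonzero solution of $K_qF=0$ which is $O(|E||v|^{q/2-\varepsilon})$. This contradicts Lemma~\ref{local}(i).

{\it Case 2: $t\to\infty$ and $t=o(N)$.} Rescale by $t$. By Lemma~\ref{hol}(ii), $F=\Im(\F mf)+o(\Omega)$ away from the holes. Here $f$ is single-valued, since $F$ and $m$ change sign across the same cuts. Divide $f$ by the value of $\rho_j^{-1+2\varepsilon}\rho^{-\varepsilon}$ at $v_*$. By Montel's theorem, a subsequence converges to a nonzero holomorphic function of $Z/t$ on the plane minus at most two points. At these points it grows with exponent less than $1$, so it is entire. At infinity it tends to zero. This is impossible.

{\it Case 3: $t\asymp N$.} In the same way, $N^{1-\varepsilon}f$ converges to a nonzero holomorphic function of $z/N$ inside $\D''$, with removable singularities at the holes. On $\D''\setminus\D'$ it agrees with the limit of $N^{1-\varepsilon}f_0/m$. By reflection it extends holomorphically to the whole sphere, and it vanishes at infinity. This is impossible as well.

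The argument also shows that $\Kt F=0$ forces $F=0$ on $\D''$. By \eqref{outer}, $F$ then vanishes everywhere.
\end{proof}

In particular these regions can be tiled, so that $\Xi$ is defined.

\begin{lemma}\label{lim}
Let the holes be separated, with convergent $v_l/N$, and fix $u,u'$. Then $\Kt^{-1}(v_j+u,v_j+u')$ converges to a limit $A_{q_j}(u,u')$ that depends only on $q_j$ and $\lim\zeta_j$. We have $A_0(u,u')=A(u-u')$. For $i\ne j$,
$$\Kt^{-1}(v_i+u,v_j+u')=o(|C_i/C_j|).$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{est} to a column of $\Kt^{-1}$. This gives the last claim. It also shows that subsequential limits near $v_j$ exist and are $O(|E||u|^{q_j/2-1+\varepsilon})$. Any two limits solve the same inhomogeneous equation, so they agree by Lemma~\ref{local}(i). For charge zero, $A$ is such a solution.
\end{proof}

\section{Solutions with a source at one hole}\label{glue}

Let $i\ne j$. If there is an exceptional pair, let it be $\{i,j\}$. For $\beta\in\mathbb C$ put
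$$\mathsf S_{ij}\beta=\frac{\beta}{z_i-z_j}+\frac{\bar\beta}{z_i-\bar z_j}.$$
Functions from Section~\ref{one} are centred at the hole in question and formed with its value of $\zeta$.

\begin{lemma}\label{gl}
Let $\psi$ be a real function on the plane with hole $j$, such that $K_{q_j}\psi$ has bounded size and bounded support, and
$$\psi=\Im(\eta EZ^{q_j/2-1})+O(|E||v|^{q_j/2-2}),\qquad \eta=O(1).$$
Put $\varphi=\Kt^{-1}K_{q_j}\psi$ and $\beta=\eta\,z_x(v_j)/C_j$. Then $\varphi=\psi+O(d^{-\kappa})$ at bounded distance from $v_j$. At bounded distance from $v_i$,
$$\varphi=F^\xi+O\big(|C_i/C_j|\,d^{-1-\kappa/2}\big),\qquad \xi=C_i\,\mathsf S_{ij}\beta.$$
\end{lemma}

\begin{proof}
Let $r(z)=\beta/(z-z_j)+\bar\beta/(z-\bar z_j)$. We start from the function $\Im(\F mr)$. Its size is at most of order
$$\Omega_0=\frac{|\F|\,\mu}{|C_j|\,\rho_j}\le\frac{\Omega}{|C_j|}.$$
By Lemma~\ref{hol}(i), it solves the equations up to $O(\Omega_0\rho^{-2})$. We modify it near the holes and near the boundary.

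Let $s=d^{1/4}$. Within distance $s$ of $v_j$, replace it by $\psi$. Within distance $s$ of any other $v_l$, replace it by $F^{\xi}$ with $\xi=C_lr(z_l)$. Interpolate by smooth cutoffs between the radii $s$ and $2s$. In these annuli, by (R1) and Lemma~\ref{local}(ii), the two functions differ by
$$O\big(\Omega_0\,(1/s+s/d+s^2/N)\big)=O(\Omega_0/s).$$

Next choose a hyperbolic circle $\mathcal C$ well inside $\D$ that surrounds the holes and cuts. Outside $z(\mathcal C)$ and its mirror image, $mr$ is holomorphic, real on the real axis, and zero at infinity. By Cauchy's formula it is an integral over $u\in z(\mathcal C)$ of functions $\nu/(z-u)+\bar\nu/(z-\bar u)$. Replace the integral by a Riemann sum with $N$ terms. Each $\nu$ is a real combination of the values of $\G$ at two neighbouring white triangles near $z^{-1}(u)$, with coefficients $O(|\nu/\G|)$.

By (R3), there is therefore a real combination of columns of $K^{-1}$, indexed by triangles along $\mathcal C$, which equals $\Im(\F mr)+O(N^{-\kappa}\Omega_0)$ in an annulus between $\mathcal C$ and $\partial\D$. Outside $\mathcal C$ it solves the equations of the whole region exactly. We switch to it in this annulus by a smooth cutoff.

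Call the result $\varphi_0$. Then $\Kt(\varphi-\varphi_0)$ is supported in $\D$ and is $O(d^{-\kappa}\Omega_0/\rho)$. By Lemma~\ref{est},
$$\varphi-\varphi_0=O(d^{-\kappa}\Omega/|C_j|).$$
Near $v_j$ we have $\Omega\asymp|C_j|$. Near $v_i$ we have $\Omega\asymp|C_i|\,d^{-1+\kappa/2}$.
\end{proof}

\section{Transferring charge}\label{charge}

By \eqref{sinh} and $\sum q_l=0$, the right side of \eqref{main} equals
\begin{multline}\label{Pi}
\Pi=\prod_l\gamma_{|q_l|}\,|\zeta_l|^{q_l(q_l-1)/2}\big(4|z_x(v_l)|\Im z_l\sin\theta_l\big)^{q_l^2/4}e^{q_lU_l}\\
\times\prod_{k<l}\big(|z_k-z_l|\,|z_k-\bar z_l|\big)^{q_kq_l/2}.
\end{multline}

\begin{lemma}\label{transfer}
Take separated holes of total charge $-2$. The values of $\Xi$ obtained by raising hole $i$ and by raising hole $j$ differ by $o(1)$.
\end{lemma}

\begin{proof}
Form $m$, $C_l$ and $\Pi$ with the unraised charges. The unraised matrix has two more columns than rows. It has full rank, because raising hole $j$ makes it invertible. So its kernel is a plane. By linear algebra, the number of tilings after raising hole $l$ is proportional to the absolute determinant of $(\lambda_l,\lambda'_l)$ on this plane, with a factor independent of $l$.

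Apply Lemma~\ref{gl} to the configuration in which hole $j$ is raised, taking for $\psi$ the functions $F^\xi$ of the unraised hole. On black triangles deleted by the raising, extend $\varphi$ by the values of $\psi$. This produces the kernel.

Raising hole $j$ multiplies $m$ by $(z-z_j)(z-\bar z_j)$, apart from a negligible shift of $z_j$. So the kernel elements are described by the functions $\Im(\F m\,(\alpha+\alpha'z))$ with real $\alpha,\alpha'$. Near hole $l\in\{i,j\}$ they equal $F^{\xi}$ with $\xi=C_l(\alpha+\alpha'z_l)$, up to a relative error $o(1)$. By Lemma~\ref{local}(iii), the determinant in the coordinates $\alpha,\alpha'$ is
$$J_l\,|C_l|^2\Im z_l\,(1+o(1)).$$

On the other hand, (R1) gives $e^{2U}\sim|\F|^2/|z_x|$ and $U(v+(1,0))-U(v)=\log|\zeta|+o(1)$. So raising a hole $l$ of charge $q$ multiplies $\Pi$ asymptotically by
$$\frac{\gamma_{|q+2|}}{\gamma_{|q|}}\,|\zeta_l|^{q-1}\frac{|\F(v_l)|^2}{|z_x|}\big(4|z_x|\Im z_l\sin\theta_l\big)^{q+1}\prod_{k\ne l}\big(|z_k-z_l||z_k-\bar z_l|\big)^{q_k}.$$
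By \eqref{C}, this is $\frac2\pi J_l|C_l|^2\Im z_l$. Hence the counts and the values of $\Pi$ have asymptotically the same ratio.
\end{proof}

\section{Moving the holes}\label{move}

Let $\Delta_l$ denote the change of a quantity when hole $l$, of nonzero charge, moves one step in a given lattice direction.

\begin{lemma}\label{mixed}
{\rm(i)} For separated holes and a horizontal step, $\Delta_j\Xi=o(1)$.

{\rm(ii)} Let $i,j$ be as in Section~\ref{glue}. For any two lattice directions,
$$\Delta_i\Delta_j\Xi=\Delta_iY+\Delta_jY'+O(d^{-2-\kappa/2}),$$
where $Y$ and $Y'$ are functions of the positions that are $O(d^{-2})$.
\end{lemma}

\begin{proof}
Represent each moving hole by its side parallel to the motion. Let $\psi_l$, $\eta_l$, $\lambda_l$ be as in Lemma~\ref{local}(iv). Let $\varphi_l$ be the corresponding function of Lemma~\ref{gl}.

Moving a hole of positive charge restores $B(0,0)$ and deletes $B(q,0)$. Moving a hole of negative charge deletes $W(0,0)$ and restores $W(q,0)$. By Cramer's rule, the count is multiplied by $|\lambda_l\varphi_l|$. For a horizontal step this tends to $|\zeta_l|^{q_l}$, as does the ratio of the values of $\Pi$. This proves (i).

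If both holes move, the count is multiplied by $|\det(\lambda_k\varphi_l)_{k,l\in\{i,j\}}|$. Therefore
$$\Delta_i\Delta_j\log M=\log|1-X|,\qquad X=\frac{\lambda_i\varphi_j\cdot\lambda_j\varphi_i}{\lambda_i\varphi_i\cdot\lambda_j\varphi_j}.$$
Let $\dot z_l$ be the derivative of $z$ at $v_l$ in the direction of motion. It takes the place of $z_x(v_l)$ in \eqref{C} and in Lemma~\ref{gl}. By Lemma~\ref{local}(iv), the real-linear map of rank one
$$\mathsf T_l\alpha=\frac{\eta_l\dot z_l}{C_l}\cdot\frac{\lambda_lF^{C_l\alpha}}{\lambda_l\psi_l}$$
is given by
$$\mathsf T_l\alpha=\frac{q_l\dot z_l}{2}\,(\alpha+\omega_l\bar\alpha),\qquad \omega_l=\frac{\eta_l\,\overline{C_l}}{\bar\eta_l\,C_l}.$$
Lemma~\ref{gl} now yields
$$X=\operatorname{tr}(\mathsf T_i\mathsf S_{ij}\mathsf T_j\mathsf S_{ji})+O(d^{-2-\kappa/2}).$$
The trace of $\alpha\mapsto u\alpha+u'\bar\alpha$ is $2\Re u$. So the terms free of $\omega_i$ and $\omega_j$ add up to
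$$-\frac{q_iq_j}{2}\Re\left(\frac{\dot z_i\,\dot z_j}{(z_i-z_j)^2}+\frac{\dot z_i\,\overline{\dot z_j}}{(z_i-\bar z_j)^2}\right).$$
By \eqref{Pi}, this is $-\Delta_i\Delta_j\log\Pi+O(d^{-3})$. Note that all factors of $\Pi$ belonging to a single hole drop out of the mixed difference exactly.

Every other term has the form $(\F(v_l)/\overline{\F(v_l)})^{\pm1}g$ with $l\in\{i,j\}$, where $g=O(d^{-2})$ and $\Delta_lg=O(d^{-3})$. A step $e$ of hole $l$ multiplies the first factor by $w+O(1/N)$, where $w=(E(e)/\overline{E(e)})^{\pm1}$. The number $E(e)$ is one of $\zeta$, $1/(1-\zeta)$, $\zeta/(1-\zeta)$, or a reciprocal of one of them. None of these is real. So $w$ stays away from $1$, and it varies on the scale $N$. The term is therefore $\Delta_l$ of itself divided by $w-1$, up to $O(d^{-3})$.

Since $\log|1-X|=-X+O(d^{-4})$, part (ii) follows.
\end{proof}

\section{A close pair, and the proof of Theorem~\ref{th1}}\label{pair}

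\begin{lemma}\label{toep}
Take separated holes, and a further point $v$ separated from them. Add the unit holes $B(v)$ and $W(v\pm(k,0))$. The resulting change of $\Xi$ tends to zero if first $N\to\infty$ and then $k\to\infty$.
\end{lemma}

\begin{proof}
We treat the plus sign; the minus sign gives the transposed determinant below. Regard $v$ as a hole of charge zero. The new matrix arises by deleting a row and a column, and reversing the signs of the $k-1$ entries between the two unit holes. By Lemma~\ref{lim} and \eqref{A}, the ratio of the counts converges to
$$\frac12\left|\det_{0\le x<k,\ 0<y\le k}\big(\mathbf 1_{x=y}-2A(x-y,0)\big)\right|=\frac12\,|\zeta|^{-k}|D_k|.$$
Here $D_k$ is the Toeplitz determinant of order $k$ with symbol $t\,(1-2\cdot\mathbf 1_{|\arg t|<\theta})$, familiar from the XX spin chain. Up to a constant of modulus one, the symbol is $\prod_{l=1,2}(-t/t_l)^{\beta_l}$, with $t_{1,2}=e^{\pm i\theta}$ and $\beta_1=\beta_2=\frac12$.

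For such a symbol, with real non-integral $\beta_l$ and $|\beta_1-\beta_2|<1$, Ehrhardt's form of the Fisher--Hartwig theorem \cite[Theorem~1.1]{DIK} states that
$$|D_k|\sim k^{-\beta_1^2-\beta_2^2}\,|t_1-t_2|^{2\beta_1\beta_2}\prod_l|G(1+\beta_l)G(1-\beta_l)|.$$
As $G(3/2)=\sqrt\pi\,G(1/2)$, the limiting ratio is asymptotic to
$$\gamma_1^2\,|\zeta|^{-k}\,(2\sin\theta/k)^{1/2}.$$
This is exactly the limit, as $N\to\infty$, of the ratio of the values of $\Pi$.
\end{proof}

We now prove \eqref{main} for every regular sequence. By Lemma~\ref{reg}, this includes Theorem~\ref{th1}.

If some charge has absolute value at least $2$, transfer two units between that hole and one of opposite sign. This lowers $\sum q_l^2$. By Lemma~\ref{transfer}, we may thus assume that all charges are $\pm1$. We use induction on the number of holes. Without holes, $\Xi=0$.

Choose a black and a white hole, at $v$ and $v'$, and keep the others fixed. Write $\Xi(u,u')$ for the value of $\Xi$ when the two chosen holes are $B(u)$ and $W(u')$.

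Draw a simple closed lattice polygon through $v$ and $v'$ which is horizontal near both points. Choose it with a bounded number of sides, so that after division by $N$ it converges to a simple polygon in $\mathcal L$ that avoids the other holes. Fix a large $k$. Let $w$ and $w'$ be the points $k$ steps from $v$ and from $v'$, taken in the same sense of rotation. Removing the segments $vw$ and $v'w'$ leaves two disjoint arcs. One joins $v$ to $w'$, and the other joins $w$ to $v'$.

Let the black hole run along the first arc and the white hole along the second, and sum Lemma~\ref{mixed}(ii) over all pairs of steps. If the holes are $s$ and $s'$ steps from the same gap, then $d\asymp k+s+s'$. Away from these positions, $d\asymp N$. So the error terms add up to $O(k^{-\kappa/2})$. The terms with $Y$ and $Y'$ telescope along each side and add up to $O(1/k)$. Hence
\begin{equation}\label{four}
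\Xi(v,v')+\Xi(w',w)-\Xi(v,w)-\Xi(w',v')=O(k^{-\kappa/2}).
\end{equation}

By Lemma~\ref{toep} and the induction hypothesis, $\Xi(v,w)$ and $\Xi(w',v')$ tend to zero as $N\to\infty$ and then $k\to\infty$. In $\Xi(w',w)$, transfer two units of charge from the black hole to the white one. This exchanges their colours. A bounded number of horizontal steps then brings them to $v$ and $v'$. By Lemmas~\ref{transfer} and \ref{mixed}(i),
$$\Xi(w',w)=\Xi(v,v')+o(1)$$
for fixed $k$. Now \eqref{four} shows that $2\,\Xi(v,v')\to0$. \qed

\section{Proof of Theorem~\ref{th2}}\label{last}

The first assertion was proved in Section~\ref{pair}. For the second, let $\Kt$ belong to the triangles $T_{q_j}(v_j)$, and let $K'$ belong to the holes $O_j+v_j$. The charges agree, so we can use the same cuts outside bounded neighbourhoods of the $v_j$. For the same reason, in each neighbourhood the numbers of rows and of columns change by the same amount.

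Pad both matrices with identity blocks at each hole, so that their index sets can be identified. Then $K'=\Kt+\sum_jV_j$, where $V_j$ is a fixed finite matrix, depending only on $O_j$, whose rows and columns belong to hole $j$. The ratio of the two counts is
$$\Big|\det\Big(I+\Kt^{-1}\sum_jV_j\Big)\Big|.$$
This is a determinant of fixed size, with one diagonal block for each hole.

Conjugate it by the diagonal matrix that equals $|C_j|$ on block $j$. By Lemma~\ref{lim}, the off-diagonal blocks tend to zero, and block $j$ tends to $I+A_{q_j}V_j$, with $A_{q_j}$ padded in the same way. Together with \eqref{main}, this proves the theorem, with
$$c(O,\zeta)=\gamma_{|q|}\,|\zeta|^{q(q-1)/2}\,(2\sin\theta)^{q^2/4}\,\big|\det(I+A_qV)\big|.\qquad\qed$$

For example, the triangles $W(0,0)$ and $B(1,2)$ meet in a vertex. For this hole the constant is $|A(1,2)|=\Im z/(\pi h)$. Take the hexagon with $a=b=\alpha t$ and $c=\beta t$, and the point $n=2\gamma t$, $x=(\beta/2+\gamma)t$ on its symmetry axis. Then \eqref{quad} gives the value
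$$\frac1{4\pi}\sqrt{\frac{\beta(2\alpha+\beta)}{\gamma(\alpha-\gamma)}},$$
in agreement with Eisenk\"olbl \cite{Ei}.

\end{document}
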